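\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\liso}{\stackrel{\sim}{\lra}}
\newcommand{\pfbegin}{{{\em Proof:}\;}}
\newcommand{\pfend}{$\Box$ \medskip}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\tw}[1]{\langle #1 \rangle}

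\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\gr}{gr}

\title{Beilinson--Bloch heights on products of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip 14pt

\begin{abstract}
We prove Beilinson's conjecture on the extension of homologically trivial
cycles for a product of any number of surfaces over a global field, and more
generally for any smooth projective variety whose Chow motive lies in the
tensor category generated by surfaces. That is, on any regular projective
model, such a cycle extends to a cycle with rational coefficients which is
homologically trivial on every closed fibre. Over a number field we deduce
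that the Beilinson--Bloch height pairing exists on these varieties in every
codimension, and that its $l$-adic local terms are rational numbers independent
of $l$. We also give a conditional result for complete intersections.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over a number field
$F$. Write $\CH^r(X)$ for its Chow group with rational coefficients and
$\CH^r(X)^0$ for the subgroup of homologically trivial classes. Beilinson
\cite{be} and Bloch \cite{bl} proposed a height pairing
\[ \CH^r(X)^0 \times \CH^{d+1-r}(X)^0 \lra \R, \]
which generalises the N\'eron--Tate pairing and whose determinant should
govern the leading term of the $L$-function of $H^{2r-1}(X)$ at the centre.
It is to be computed as an arithmetic intersection number on a regular model.
For this to make sense one needs to know that a homologically trivial cycle
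can be extended to the model so as to remain homologically, or at least
numerically, trivial on the bad fibres. Beilinson conjectured that the
stronger, homological, condition can always be met (see section 2.2 of
\cite{be}).

Say that $X$ is {\em of surface type} if, over a finite extension of the
ground field, its Chow motive is a direct summand of a sum of Tate twists of
motives of products of smooth projective varieties of dimension at most two.
This class is closed under products. It contains all products of surfaces, all
abelian varieties, the Hilbert schemes of points of an arbitrary surface
\cite{dcm} and, in characteristic zero, the smooth projective moduli spaces of
stable sheaves on K3 and abelian surfaces \cite{bu}. We prove the conjecture
for all these varieties, with no restriction on the dimension, the codimension
or the reduction.

\begin{ithm}\label{A}
Let $X$ be a variety of surface type over a global field and let $\CX$ be any
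regular projective model of $X$. Every $z \in \CH^r(X)^0$ extends to an element
of $\CH^r(\CX)$ whose class in $H^{2r}(\CX \times k(v)^{ac},\Q_l(r))$ vanishes
for every finite place $v$ and every prime $l$ invertible in the residue field
$k(v)$.
\end{ithm}

The same holds for the pull-back of $z$ to an alteration of $X$, so we need not
assume that a regular model exists in order to draw the following conclusion.

\begin{icor}\label{B}
Let $X$ be a variety of surface type over a number field. The Beilinson--Bloch
height pairing is defined on $\CH^r(X)^0 \times \CH^{d+1-r}(X)^0$ for all $r$.
For two homologically trivial cycles of these codimensions with disjoint
supports, Beilinson's $l$-adic linking number at a finite place $v \nmid l$ is a
rational number which does not depend on $l$.
\end{icor}

For general $X$ the conjecture remains open. However our argument shows that in
many cases it requires no positivity hypothesis on the special fibre.

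\begin{ithm}\label{C}
Assume that homological and numerical equivalence coincide on smooth projective
varieties over finite fields. Then the conclusion of theorem \ref{A} holds for
every smooth projective variety over a global function field, and the
conclusions of theorem \ref{A} and corollary \ref{B} hold for every smooth
complete intersection in projective space over a number field.
\end{ithm}

The problem is local. To a Chow motive $M$ over a local field we attach the
weight complex of its nearby motive, viewed as a complex of motives modulo
homological equivalence over the residue field. The obstruction to extending a
homologically trivial cycle vanishes provided that this complex splits and that
one component of its monodromy operator has an {\em algebraic} inverse.
Homological motives are not known to form an abelian category, so neither
condition is a formal consequence of the weight-monodromy conjecture. For a
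semistable surface, however, the transcendental motives of the components of
the special fibre sit in a single degree of the complex and no differential can
meet them. What is left is built from curves and so lies in a semisimple
category. Hence the complex splits. A splitting, unlike semisimplicity, passes
to tensor products. Finally, purity of the Galois representation shows that the
relevant component of the monodromy operator is bijective on cohomology, and
the Cayley--Hamilton theorem provides its algebraic inverse.

The closest earlier result is that of Zhang \cite{zh2}, who constructed
numerically trivial extensions, and so the height pairing, for the product of
one curve and one surface. This generalised the work of Gross and Schoen
\cite{grs} on products of three curves. K\"unnemann \cite{ku3} constructed the
pairing on abelian varieties. Bloch, Gillet and Soul\'e \cite{bgs}, K\"unnemann
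\cite{ku2} and Zhang \cite{zh1} studied cycles on a general semistable fibre
assuming the standard conjectures, including the one of Hodge type, for its
strata. In \cite{zh2} these conjectures are verified for the threefolds which
occur there. Our proof of theorem \ref{A} uses no such statement about products
of surfaces. Products of surfaces do satisfy the weight-monodromy conjecture, so
that Beilinson's $l$-adic version of the pairing was already available for
them. As Liu \cite{liu} points out, it could a priori depend on $l$ and on an
embedding of $\Q_l$ in $\mathbb{C}$; corollary \ref{B} shows that it does not.
The nearby motives we use are Ayoub's \cite{ay1}, \cite{ay2} and the weight
complexes are Bondarko's \cite{bo1}. The two were combined, in order to study
$p$-adic monodromy and the Clemens--Schmid complex, in \cite{bkv} and
\cite{bgv}. Isolating a part of the weight spectral sequence which is confined
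to the middle cohomology of the strata, so that it has no differentials, is a
device used in \cite{ty}, where that part is cut out by Hecke operators.

\section{The main theorem}\label{s1}

An algebraic closure of a field $F$ is denoted $F^{ac}$. Chow groups and
motives always have rational coefficients. If $X$ is smooth and projective over
$F$ we write $h(X)$ for its (cohomological) Chow motive, and we normalise the
twist $M \mapsto M\tw{r}$ so that
\[ \Hom(\one,h(X)\tw{r})=\CH^r(X). \]
A class in this group is {\em homologically trivial} if its image in
$H^{2r}(X \times F^{ac},\Q_l(r))$ vanishes for every prime $l$ invertible in
$F$. (In characteristic zero one $l$ suffices.)

Let $K$ be a non-archimedean local field of any characteristic, with ring of
integers $\CO$, uniformiser $\varpi$ and finite residue field $k$ of
characteristic $p$. When we work over $K$ or $k$, the letter $l$ denotes a prime
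different from $p$. Let $V$ be an $l$-adic representation of $\Gal(K^{ac}/K)$ on
which a lift of Frobenius acts with Weil numbers as eigenvalues. It carries a
weight filtration $W$ and a monodromy operator $N:V \ra V(-1)$. As in section 1
of \cite{ty} we call $V$ {\em pure of weight $n$} if
\[ N^a: \gr^W_{n+a}V \lra (\gr^W_{n-a}V)(-a) \]
is bijective for all $a>0$. A tensor product of representations which are pure
of weights $m$ and $n$ is pure of weight $m+n$ (\cite{de}, 1.6.9). We say that a
smooth projective variety, or a Chow motive, over $K$ has {\em pure cohomology}
if its $l$-adic cohomology in degree $n$ is pure of weight $n$, for all $n$ and
$l$.

An $\CO$-scheme $\CX$ is {\em strictly semistable} if Zariski locally it is
smooth over some $\CO[T_1,\dots,T_m]/(T_1\cdots T_m-\varpi)$. In that case we
write $Y_i$ for the irreducible components of its special fibre $Y$, and for a
non-empty set $I$ of indices we put $Y_I=\bigcap_{i\in I}Y_i$. These {\em
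strata} are smooth over $k$.

If $\CW$ is a regular scheme, projective and flat over $\CO$, we call an element
of $\CH^r(\CW)$ {\em flat} if its class in $H^{2r}(\CW\times k^{ac},\Q_l(r))$
vanishes for all $l$. Here is the local form of our result.

\begin{thm}\label{mt}
Let $X$ be a smooth projective variety over $K$. Suppose that there is a finite
extension $K'/K$ for which one of the following holds.
\begin{enumerate}
\item The motive $h(X_{K'})$ is a direct summand of a finite sum of motives
$h(X_1\times\cdots\times X_n)\tw{m}$, where each $X_i$ is smooth and projective
over $K'$ and either has dimension at most $2$ or has a smooth projective model.
\item $X$ has pure cohomology, and $X_{K'}$ has an alteration which is the
generic fibre of a projective strictly semistable scheme such that homological
and numerical equivalence agree on all products $Y_I\times Y_J$ of two strata.
\end{enumerate}
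Let $\CW$ be a regular scheme, projective and flat over $\CO$, and let
$\varphi:\CW_K\ra X$ be a $K$-morphism. Then for every $z\in\CH^r(X)^0$ the class
$\varphi^*z$ extends to a flat element of $\CH^r(\CW)$.
\end{thm}

Pure cohomology is known for smooth complete intersections in projective space
(\cite{sch}, theorem 9.6) and for varieties coming from a global function field
(\cite{de}, 1.8.4). The condition on the strata in (2) holds if their motives are
sums of Tate motives. By the Tate conjecture for abelian varieties over finite
fields, recently obtained in \cite{oa} (see theorem 3.1 of \cite{mi}), it holds
more generally if their motives are summands of sums of twists of motives of
abelian varieties. We make no use of this last remark.

We now give the global consequences. Let $F$ be a global field and let $S$ be
the spectrum of its ring of integers, or the corresponding complete curve. Let
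$X/F$ be smooth, projective and geometrically connected of dimension $d$, and
suppose that $X\times F_v$ satisfies (1) or (2) for every finite place $v$. This
is so if $X$ is of surface type. By the results just quoted and theorem 6.5 of
\cite{dj}, it is also so in the situation of theorem \ref{C}. The statements of
the introduction are therefore contained in the next two corollaries.

\begin{cor}\label{glob}
Let $\CW$ be a regular scheme, projective and flat over $S$, with smooth generic
fibre, and let $\varphi:\CW_F\ra X$ be an $F$-morphism. For every
$z\in\CH^r(X)^0$ the class $\varphi^*z$ has an extension to $\CW$ which is flat
at all finite places.
\end{cor}

\pfbegin
Choose any extension $\bar z$. By smooth and proper base change it is flat at
the places over which $\CW$ is smooth. Let $v$ be one of the finitely many other
places. The scheme $\CW\times\CO_{F_v}$ is regular, so theorem \ref{mt} provides
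a flat extension of $\varphi^*z$ to it. By the localisation sequence this differs
from the pull-back of $\bar z$ by the class of a cycle $V_v$ supported on the
fibre at $v$. The class $\bar z+\sum_v V_v$ is then flat everywhere.
\pfend

Suppose that $F$ is a number field. By theorem 8.2 of \cite{dj} we can choose
$\CW$ as above with $\varphi$ an alteration. Given $z\in\CH^r(X)^0$, choose an
extension of $\varphi^*z$ which is flat at all finite places, and equip it with a
Green current whose associated form is zero. (This is possible because $z$ is
homologically trivial.) Call the resulting element of the arithmetic Chow group
\cite{gs2} $\hat z$. For $w\in\CH^{d+1-r}(X)^0$ set
\[ \tw{z,w}=(\deg\varphi)^{-1}\,\widehat{\deg}(\hat z\cdot\hat w)\in\R. \]
If $z$ and $w$ are represented by cycles with disjoint supports, we regard
$\varphi^*z$ and $\varphi^*w$ as classes supported on the inverse images of these
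supports. Over $\CO_{F_v}$, take any extensions supported on the closures of the
inverse images and add vertical cycles to make them flat. The product with
supports \cite{gs1} of the resulting classes $\tilde z$ and $\tilde w$ is a
zero-cycle class on the special fibre, and we set
\[ \tw{z,w}_v=(\deg\varphi)^{-1}\deg_{k(v)}(\tilde z\cdot\tilde w)\in\Q. \]
The contribution of $v$ to $\tw{z,w}$ is $\tw{z,w}_v\log\#k(v)$.

\begin{cor}\label{height}
The numbers $\tw{z,w}$ and $\tw{z,w}_v$ do not depend on the choice of $\CW$,
$\varphi$, the flat extensions or the Green currents. For $v\nmid l$ the number
$\tw{z,w}_v$ equals Beilinson's $l$-adic linking number of $z$ and $w$ at $v$.
\end{cor}

\pfbegin
Once flat extensions exist this is the argument of \cite{be} (see also
\cite{ku1}), which we recall. A flat class of codimension $r$ has intersection
number zero with any vertical subvariety $V$ of dimension $r$. Indeed, by the
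projection formula this number is a rational multiple of the degree of the
pull-back of the class to a smooth projective alteration of $V$, and that
pull-back is homologically trivial. The arithmetic classes which vanish in the
Chow group of the generic fibre are spanned by vertical cycles and by classes
$(0,\eta)$ with $\eta$ a smooth form. The class $\hat z$ is orthogonal to the
former as we have just seen, and to the latter because its associated form is
zero. So $\widehat{\deg}(\hat z\cdot\hat w)$ is independent of the choice of
$\hat w$, and by symmetry of that of $\hat z$. In the same way
$\deg(\tilde z\cdot\tilde w)$ is independent of the flat extensions. Any two
choices of $(\CW,\varphi)$ are dominated by a third, and pull-back along an
alteration preserves flatness and multiplies intersection numbers by the degree.
This proves the first assertion.

The $l$-adic linking number is also multiplied by $\deg\varphi$ under pull-back.
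On a regular model it is computed as follows (\cite{be}, section 2). Extend the
two cycle classes to $l$-adic classes, each supported on the union of the
special fibre and the closure of the original support, in such a way that the
first vanishes in the cohomology of the geometric special fibre. Then take the
trace of their cup product. The cycle classes of $\tilde z$ and $\tilde w$ are
such extensions, and the trace of their product is
$\deg(\tilde z\cdot\tilde w)$.
\pfend

We close this section with some facts about pure motives over $k$. Let $\Mot$
be the category of motives over $k$ modulo homological equivalence. It is a
pseudo-abelian $\Q$-linear tensor category with realisations
$P\mapsto H_l^*(P)$, and a morphism is zero exactly when it is zero on $H_l^*$
for every $l$. We have
\[ H^j_l(h(Z)\tw{r})=H^{j+2r}(Z\times k^{ac},\Q_l(r)), \]
so Frobenius acts on $H^j_l(P)$ with eigenvalues of weight $j$. If $\CC$ is a
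collection of smooth projective $k$-schemes, let $\Mot(\CC)$ be the full
subcategory of direct summands of finite sums of objects $h(Z)\tw{r}$ with
$Z\in\CC$ and $r\in\Z$. Write $\CA$ for $\Mot(\CC)$ when $\CC$ consists of all
such schemes of dimension at most one.

\begin{lem}\label{mot}
\begin{enumerate}
\item Let $u:P\ra P'$ be a morphism in $\Mot$ which is bijective on cohomology.
If $P$ and $P'$ are abstractly isomorphic, then $u$ is an isomorphism.
\item Suppose that homological and numerical equivalence agree on $Z\times Z'$
for all $Z,Z'\in\CC$. Then $\Mot(\CC)$ is abelian and semisimple. In particular
every bounded complex in $\Mot(\CC)$ is homotopy equivalent to one with zero
differentials, and every morphism in $\Mot(\CC)$ which is bijective on cohomology
is an isomorphism. This applies to $\CA$.
\item If $Z$ is smooth and projective of dimension at most $2$, then
$h(Z)\cong T\oplus A$ where $A\in\CA$ and
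$\Hom(T,B)=\Hom(B,T)=0$ for all $B\in\CA$.
\end{enumerate}
\end{lem}

\pfbegin
In the first part we may take $P'=P$. By theorem 2 of \cite{km} the
characteristic polynomial of $u$ on each $H^j_l(P)$ has rational coefficients
and is independent of $l$. The product $q$ of these polynomials therefore
satisfies $q(u)=0$ in $\Mot$. As $q(0)\neq0$, the map $u$ has an inverse in
$\Q[u]$.

In the second part the functor from $\Mot(\CC)$ to numerical motives is fully
faithful, and its essential image is closed under finite sums and direct
summands. So the assertion follows from Jannsen's semisimplicity theorem
\cite{ja}. It applies to $\CA$ because the two equivalence relations agree in
dimension at most two.

For the third part we may suppose that $Z$ is a connected surface. We use
Murre's decomposition of $h(Z)$ as refined in \cite{kmp}, applied over the field
of constants of $Z$. All its terms lie in $\CA$ except for the transcendental
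motive $T$. The cohomology of $T$ is the orthogonal complement in
$H^2(Z\times k^{ac},\Q_l)$ of the span $D$ of the divisor classes, and the cup
product is non-degenerate on $D$. If $C$ has dimension at most one then, up to
twist, its cohomology in even degrees is spanned by algebraic classes over
$k^{ac}$. Thus a morphism $h(C)\tw{r}\ra h(Z)$ maps $H^2_l$ into $D$, which meets
$H^2_l(T)$ trivially. Dually, the coordinates of the map on $H^2_l$ induced by a
morphism $h(Z)\ra h(C)\tw{r}$ are given by cup product with elements of $D$, and
so they vanish on $H^2_l(T)$.
\pfend

In section \ref{s2} we attach to $z$ an obstruction class $o(z)$ whose vanishing
implies the conclusion of theorem \ref{mt}. Sections \ref{s3} and \ref{s4} are
devoted to showing that $o(z)=0$.

\section{The obstruction to a flat extension}\label{s2}

For a scheme $Z$ of finite type over $\CO$ let $\DM(Z)$ be the stable
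$\infty$-category of Beilinson motives over $Z$ \cite{cd1}; equivalently, of
\'etale motives with rational coefficients \cite{ay2}. We will use the following
properties, for which see \cite{cd1}, \cite{cd2} and \cite{ay2}.
\begin{itemize}
\item The categories $\DM(Z)$ are compactly generated and carry the six
operations, with localisation, smooth and proper base change and purity. The
operations preserve the subcategories $\DM_c(Z)$ of compact objects, and direct
images commute with filtered colimits. Pull-back along a finite universal
homeomorphism is an equivalence.
\item Put $A\tw{r}=A(r)[2r]$. If $Z$ is regular then
$\Hom(\one_Z,\one_Z\tw{r})=\CH^r(Z)$.
\item There are $l$-adic realisation functors on the $\DM_c(Z)$ which commute with
the six operations.
\end{itemize}
If $f:Z\ra\Spec K$ or $f:Z\ra\Spec k$ is proper we put $h(Z)=f_*\one_Z$. This
agrees with our earlier notation, Chow motives being a full subcategory of the
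homotopy category of $\DM_c$. For $A$ in $\DM_c(K)$ or $\DM_c(k)$ we write
$H^n_l(A)$ for the cohomology of the geometric stalk of its realisation, with its
Galois action. Let $i$ and $j$ denote the inclusions of the special and generic
fibres, for $\Spec\CO$ or for any scheme over it.

We also need the following facts about weights.
\begin{itemize}
\item The categories $\DM_c(\CO)$ and $\DM_c(k)$ carry bounded Chow weight
structures (\cite{he}, \cite{bo2}), which we normalise so that $[1]$ raises
weights by one. Over $k$ the objects of weight $0$ are the Chow motives. If
$f:\CW\ra\Spec\CO$ is projective and $\CW$ is regular, then $f_*\one\tw{r}$ has
weight $0$ and $i^!f_*\one\tw{r}$ has weights $\geq0$.
\item There is an exact weight complex functor from $\DM_c(k)$ to the bounded
homotopy category of Chow motives, which is the identity on Chow motives
\cite{bo1}. It is symmetric monoidal \cite{ao} and commutes with weight exact
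functors \cite{so}. An object of weights $\geq a$ is sent to a complex
concentrated, up to homotopy, in degrees $\leq -a$.
\end{itemize}
Passing to homological equivalence we obtain an exact symmetric monoidal functor
\[ t:\DM_c(k)\lra K^b(\Mot). \]
For $A\in\DM_c(k)$ there is a Frobenius equivariant weight spectral sequence
$E_1^{a,b}=H^b_l(t(A)^a)\Rightarrow H^{a+b}_l(A)$, functorial from $E_2$ on
\cite{bo1}. As $E_1^{a,b}$ has weight $b$, it degenerates at $E_2$ and gives
isomorphisms
\begin{equation}\label{wss}
\gr^W_b H_l^{a+b}(A)\cong H^a\bigl(H^b_l(t(A)^\bullet)\bigr)
\end{equation}
which are natural in $A$.

Put $\chi=i^*j_*:\DM(K)\ra\DM(k)$. If $M\in\DM_c(K)$ and $z:\one\ra M$ is a
morphism, let $s(z)$ be the composite
\[ \one\lra\chi(\one)\stackrel{\chi(z)}{\lra}\chi(M), \]
and define
\[ o(z)=t(s(z))\in\Hom_{K^b(\Mot)}(\one,t\chi(M)). \]
Clearly $o(u\circ z)=t\chi(u)\circ o(z)$ for any $u:M\ra M'$. So $o(z)=0$
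implies $o(u\circ z)=0$, and the converse holds if $u$ is a split injection.

\begin{prop}\label{obs}
Let $X/K$ be smooth and projective and let $z\in\CH^r(X)$ satisfy $o(z)=0$. Then
for all $\CW$ and $\varphi$ as in theorem \ref{mt} the class $\varphi^*z$ has a
flat extension to $\CW$.
\end{prop}

\pfbegin
Let $f:\CW\ra\Spec\CO$ be the structure map and put $\CM=f_*\one\tw{r}$, so that
$\Hom(\one,\CM)=\CH^r(\CW)$ and $j^*\CM=h(\CW_K)\tw{r}$. Choose an extension
$\bar z:\one\ra\CM$ of $\varphi^*z$. Localisation gives an exact triangle
\[ i^!\CM\stackrel{\alpha}{\lra}i^*\CM\stackrel{\beta}{\lra}\chi(j^*\CM)
\lra i^!\CM[1], \]
and $\beta\circ i^*\bar z=s(\varphi^*z)$. Since $o(\varphi^*z)=0$, there is a
morphism $\gamma:\one\ra t(i^!\CM)$ with $t(\alpha)\circ\gamma=t(i^*\bar z)$.

We claim that $\gamma=t(c)$ for some $c:\one\ra i^!\CM$. As $i^!\CM$ has weights
$\geq0$, there is a Chow motive $P$ and a map $P\ra i^!\CM$ whose cone $B$ has
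weights $\geq1$. Then $\Hom(\one,t(B))=0$, so $\gamma$ lifts to a morphism
$\one\ra P$ in $\Mot$. This is the class of an algebraic cycle, and hence comes
from a morphism of Chow motives. The claim follows.

By adjunction $c$ gives a map $i_*\one\ra\CM$. Let $V:\one\ra\CM$ be its
composite with $\one\ra i_*\one$. Then $j^*V=0$ and $i^*V=\alpha\circ c$. Thus
$z^\flat=\bar z-V$ is an extension of $\varphi^*z$ with $t(i^*z^\flat)=0$. The
class of $z^\flat$ in
\[ H^0_l(i^*\CM)=H^{2r}(\CW\times k^{ac},\Q_l(r)) \]
is fixed by Frobenius, and by (\ref{wss}) its image in $\gr^W_0$ is zero. As
Frobenius has no non-zero fixed vector of negative weight, the class is zero.
\pfend

\begin{lem}\label{desc}
Let $z:\one\ra M$ be a morphism in $\DM_c(K)$ and let $z':\one\ra M'$ be its
pull-back to a finite extension $K'/K$. If $o(z')=0$ then $o(z)=0$.
\end{lem}

\pfbegin
Let $k'$ be the residue field of $K'$, and let $g:\Spec K'\ra\Spec K$ and
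$\bar g:\Spec k'\ra\Spec k$ be the natural maps. Write $\chi'$ and $t'$ for the
analogues of $\chi$ and $t$ for $K'$ and $k'$. The unit $u:M\ra g_*M'$ is a split
injection: in the separable case it is split by a multiple of the trace, and in
the purely inseparable case it is an isomorphism. So it suffices to prove that
$o(u\circ z)=0$. Proper base change for $\Spec\CO_{K'}\ra\Spec\CO$ identifies
$\chi(g_*M')$ with $\bar g_*\chi'(M')$, and $s(u\circ z)$ with the composite
\[ \one\lra\bar g_*\one\stackrel{\bar g_*s(z')}{\lra}\bar g_*\chi'(M'). \]
The functor $\bar g_*$ is weight exact. On Chow motives it regards a variety over
$k'$ as a scheme over $k$, and so it preserves homological triviality of
morphisms. Hence $t\bar g_*\cong\bar g_*t'$, and $t(\bar g_*s(z'))$ vanishes
because $o(z')$ does.
\pfend

\section{Nearby motives for semistable reduction}\label{s3}

We recall Ayoub's construction of unipotent nearby motives by means of the
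logarithm motive (section 3.6 of \cite{ay1} and sections 10 and 11 of
\cite{ay2}). The element $\varpi$ of $K^\times\otimes\Q=\Hom(\one(-1),\one[1])$
defines an extension
\[ \one\lra\CK\lra\one(-1) \]
in $\DM_c(K)$. Put $L_n=\Sym^n\CK$ and $\Log=\varinjlim_n L_n$. This is a
commutative algebra in $\DM(K)$, and the derivations $L_n\ra L_{n-1}(-1)$ induced
by $\CK\ra\one(-1)$ give an exact triangle
\[ \one\lra\Log\stackrel{N}{\lra}\Log(-1)\lra\one[1]. \]
For $f:\CX\ra\Spec\CO$ of finite type, with fibres $f_K$ and $f_k$, set
\[ \Upsilon_{\CX}(A)=i^*j_*(A\otimes f_K^*\Log)\qquad(A\in\DM(\CX_K)). \]
We drop the subscript when $\CX=\Spec\CO$. These functors are lax monoidal and
commute with twists, with smooth pull-back and with proper push-forward. The
unit $\one\ra\Upsilon(\one)$ is an isomorphism. For $M\in\DM(K)$ there is a
natural exact triangle
\begin{equation}\label{mon}
\chi(M)\lra\Upsilon(M)\stackrel{N}{\lra}\Upsilon(M)(-1)\lra\chi(M)[1].
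\end{equation}

Suppose that $\CX$ is strictly semistable. Fix a component $Y_a$ of its special
fibre and let $\nu:Y_a^0\ra Y_a$ be the inclusion of the complement of the other
components. Ayoub proves that for every $E\in\DM(K)$ the adjunction map
\begin{equation}\label{ay}
\Upsilon_{\CX}(f_K^*E)|_{Y_a}\lra\nu_*\nu^*\bigl(\Upsilon_{\CX}(f_K^*E)|_{Y_a}\bigr)
\end{equation}
is an isomorphism. (This is th\'eor\`eme 3.3.10 of \cite{ay1}, applied to the
specialisation system $i^*j_*$ and the object $E\otimes\Log$. The assertion is
local and compatible with smooth pull-back, so it suffices to know it for the
standard semistable schemes.) As $f$ is smooth along $Y_a^0$, the case $E=\one$
reads
\begin{equation}\label{ay1}
\Upsilon_{\CX}(\one)|_{Y_a}\cong\nu_*\one.
\end{equation}
The next lemma is a form of results of \cite{ay2} and \cite{bgv}. We deduce it
from (\ref{ay}) in the shape in which we will use it.

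\begin{lem}\label{ss}
Let $\CX$ be projective and strictly semistable, with generic fibre $X$ and
special fibre $Y$.
\begin{enumerate}
\item For every $E\in\DM(K)$ the product map
$\Upsilon(h(X))\otimes\Upsilon(E)\ra\Upsilon(h(X)\otimes E)$ is an isomorphism.
\item The cones of the two natural maps
\[ \bigoplus_a h(Y_a)\longleftarrow h(Y)\lra\Upsilon(h(X)) \]
lie in the triangulated subcategory of $\DM(k)$ generated by the $h(Y_I)(m)$ with
$\#I\geq2$ and $m\in\Z$. In particular $\Upsilon(h(X))$ is compact.
\end{enumerate}
\end{lem}

\pfbegin
For the first part it suffices, by proper push-forward and the projection
formula, to show that
\[ \mu:\Upsilon_{\CX}(\one)\otimes f_k^*\Upsilon(E)\lra\Upsilon_{\CX}(f_K^*E) \]
is an isomorphism. This may be checked after restriction to each $Y_a$. Over
$Y_a^0$ it follows from smooth base change and the isomorphism
$\one\cong\Upsilon(\one)$. So we need only see that the restrictions to $Y_a$ of
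the source and target of $\mu$ are both direct images from $Y_a^0$. For the
target this is (\ref{ay}). By (\ref{ay1}) the source restricts to
$\nu_*\one\otimes B$, where $B$ is pulled back from $\Spec k$. The complement of
$Y_a^0$ in the smooth $k$-scheme $Y_a$ is a divisor with strict normal crossings,
so purity for smooth pairs gives $\nu_*\one\otimes B\cong\nu_*\nu^*B$.

For the second part write $\iota_I$ for the inclusion of $Y_I$ in $Y$, and let
$\mathcal{D}$ be the triangulated subcategory of $\DM(Y)$ generated by the
$\iota_{I*}\one(m)$ with $\#I\geq2$. It is stable under the functors
$\iota_{J*}\iota_J^*$. By Mayer--Vietoris for the closed cover of $Y$ by its
components, the cone of $\one_Y\ra\bigoplus_a\iota_{a*}\one$ lies in
$\mathcal{D}$. Let $\Phi$ be the cone of $\one_Y\ra\Upsilon_{\CX}(\one)$. By
(\ref{ay1}), $\iota_a^*\Phi$ is the cone of $\one\ra\nu_*\one$. By purity,
$\iota_{a*}\iota_a^*\Phi$ is therefore a successive extension of the objects
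$\iota_{I*}\one(1-\#I)[1-\#I]$ with $a\in I$ and $\#I\geq2$. It follows that
$\iota_{J*}\iota_J^*\Phi$ lies in $\mathcal{D}$ for every non-empty $J$, and by
Mayer--Vietoris again so does $\Phi$. Now apply $f_{k*}$.
\pfend

Call a Chow motive over $K$ {\em semistable} if it is a direct summand of a finite
sum of motives $h(X_1\times\cdots\times X_n)\tw{m}$, where each $X_i$ has a
projective strictly semistable model. Inertia acts unipotently on the cohomology
of such a motive \cite{rz}. By lemma \ref{ss} and induction on $n$, if $M$ and $M'$
are semistable then $\Upsilon(M)$ is compact and
\begin{equation}\label{kun}
\Upsilon(M)\otimes\Upsilon(M')\liso\Upsilon(M\otimes M').
\end{equation}

\begin{lem}\label{real}
For semistable $M$ there are isomorphisms $H^n_l(\Upsilon(M))\cong H^n_l(M)$,
natural in $M$, which respect the weight filtrations and carry $N$, up to sign,
to the monodromy operator.
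\end{lem}

\pfbegin
See section 11 of \cite{ay2}; in the present case one can argue as follows. The
compact object $\Upsilon(M)$ is the filtered colimit of the compact objects
$\chi(M\otimes L_n)$, so this inductive system is essentially constant. Hence
\[ H^*_l(\Upsilon(M))=\varinjlim_n H^*_l(\chi(M\otimes L_n)). \]
The realisation of $\chi$ is the cohomology of the inertia group $I_K$. The union
of the realisations of the $L_n$ is a polynomial ring $\Q_l[x]$, on which $I_K$
acts by translating $x$ through the tame character, and on which $N$ acts as
$d/dx$. Let $V$ be a representation of $\Gal(K^{ac}/K)$ on which $I_K$ acts
unipotently, with monodromy operator $N_V$. In the limit over $n$, the higher
cohomology of $I_K$ on $V\otimes\Q_l[x]$ vanishes, and the invariants are the
elements $\exp(-xN_V)v$ with $v\in V$. Evaluation at $x=0$ identifies the
invariants with $V$, the operator $d/dx$ with $-N_V$, and Frobenius with a lift of
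Frobenius. Apply this to $V=H^n_l(M)$.
\pfend

\section{Computing the weight complex of $\Upsilon(M)$}\label{s4}

We say that a semistable motive $M$ over $K$ is {\em algebraically pure} if
\begin{itemize}
\item[(P1)] $t\Upsilon(M)$ is isomorphic in $K^b(\Mot)$ to a complex
$\bigoplus_aP^a[-a]$ with zero differentials;
\item[(P2)] for each $a$ there exists an isomorphism $P^{-a}\cong P^a\tw{-a}$ in
$\Mot$;
\item[(P3)] and $M$ has pure cohomology.
\end{itemize}
In (P2) we do not ask that the isomorphism be related to $N$, and the conditions
for $a$ and $-a$ are equivalent.

Assume (P1). Since $(-1)=\tw{-1}[2]$, the morphism $t(N)$ is a collection of
morphisms
\[ N:P^a\lra P^{a+2}\tw{-1} \]
in $\Mot$. By (\ref{wss}) and lemma \ref{real} we have
\begin{equation}\label{grp}
H^b_l(P^a)\cong\gr^W_bH_l^{a+b}(M),
\end{equation}
compatibly with $N$ up to sign. So (P3) says precisely that for all $a>0$ the
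morphism
\begin{equation}\label{na}
N^a:P^{-a}\lra P^a\tw{-a}
\end{equation}
is bijective on cohomology.

\begin{prop}\label{van}
Let $M$ be algebraically pure and let $z:\one\ra M$ be a morphism whose class in
$H^0_l(M)$ vanishes for all $l$. Then $o(z)=0$.
\end{prop}

\pfbegin
Apply $t$ and then $\Hom(\one,-)$ to the triangle (\ref{mon}). The degree zero
terms of the complexes $t\Upsilon(M)[-1]$ and $t\Upsilon(M)(-1)[-1]$ are $P^{-1}$
and $P^1\tw{-1}$. So we obtain an exact sequence
\[ \Hom(\one,P^{-1})\stackrel{N}{\lra}\Hom(\one,P^1\tw{-1})\lra
\Hom(\one,t\chi(M))\lra\Hom(\one,P^0). \]
The morphism $N:P^{-1}\ra P^1\tw{-1}$ is bijective on cohomology by (P3). By (P2)
and lemma \ref{mot}(1) it is therefore an isomorphism in $\Mot$. Hence the last
arrow of the sequence is injective. It sends $o(z)$ to
\[ t\Upsilon(z):\one=t\Upsilon(\one)\lra P^0. \]
Under (\ref{grp}) the $l$-adic class of this morphism is the image in $\gr^W_0$ of
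the class of $z$. It is thus zero for every $l$, which means that
$t\Upsilon(z)=0$ in $\Mot$.
\pfend

\begin{lem}\label{tens}
Finite sums, twists $M\tw{m}$ and tensor products of algebraically pure motives
are algebraically pure.
\end{lem}

\pfbegin
Sums and twists present no difficulty. Suppose that $t\Upsilon(M)$ and
$t\Upsilon(M')$ are represented by complexes with zero differentials and terms
$P^a$ and $Q^a$. By (\ref{kun}) and the monoidality of $t$, the object
$t\Upsilon(M\otimes M')$ is represented by the complex with zero differentials
and terms
\[ R^a=\bigoplus_{b+c=a}P^b\otimes Q^c. \]
This gives (P1). Moreover
\[ R^{-a}=\bigoplus_{b+c=a}P^{-b}\otimes Q^{-c}\cong
\bigoplus_{b+c=a}P^b\tw{-b}\otimes Q^c\tw{-c}=R^a\tw{-a}, \]
which is (P2). Finally (P3) follows from the K\"unneth formula, because a tensor
product of pure representations is pure.
\pfend

It remains to produce algebraically pure motives.

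\begin{prop}\label{surf}
Let $\CX$ be a projective strictly semistable $\CO$-scheme with generic fibre $X$.
\begin{enumerate}
\item If $\CX$ is smooth then $h(X)$ is algebraically pure.
\item If $\dim X\leq2$ then $h(X)$ is algebraically pure.
\item If homological and numerical equivalence agree on all products
$Y_I\times Y_J$, then every direct summand of $h(X)$ with pure cohomology is
algebraically pure.
\end{enumerate}
\end{prop}

\pfbegin
(1): By lemma \ref{ss}(2) we have $\Upsilon(h(X))=h(Y)$, so we may take $P^0=h(Y)$
and $P^a=0$ for $a\neq0$. All three conditions are then clear.

(2): Condition (P3) is the theorem of Rapoport and Zink for semistable surfaces
(\cite{rz}, Satz 2.13), together with the classical case of curves. By lemma
\ref{mot}(3) we can write
\[ \bigoplus_ah(Y_a)\cong T\oplus A \]
in $\Mot$, where $A\in\CA$ and there are no non-zero morphisms in either direction
between $T$ and the objects of $\CA$. There are then no non-zero morphisms in
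either direction between $T$ and the objects of the full triangulated subcategory
$K^b(\CA)$ of $K^b(\Mot)$.

Call an object of $K^b(\Mot)$ {\em good} if it is isomorphic to $T\oplus B$, with
$T$ placed in degree zero and $B\in K^b(\CA)$. Consider an exact triangle
\[ C_1\lra C_2\lra E\lra C_1[1] \]
with $E\in K^b(\CA)$. If $C_1=T\oplus B$ is good, then the map $E[-1]\ra C_1$
factors through $B$. So $C_2$ is the sum of $T$ and the cone of $E[-1]\ra B$, and
is good. If $C_2=T\oplus B$ is good, then the map $C_2\ra E$ vanishes on $T$. So
$C_1$ is the sum of $T$ and the fibre of $B\ra E$, and is good.

The strata $Y_I$ with $\#I\geq2$ have dimension at most one. By lemma \ref{ss}(2),
both maps in
\[ \bigoplus_ah(Y_a)\longleftarrow t(h(Y))\lra t\Upsilon(h(X)) \]
therefore have cones in $K^b(\CA)$. The left hand object is good, hence so is the
middle one, and hence so is the right hand one. By lemma \ref{mot}(2) every object
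of $K^b(\CA)$ is isomorphic to a complex with zero differentials. This proves
(P1), and shows moreover that $P^a\in\CA$ for $a\neq0$. For $a>0$ the morphism
(\ref{na}) is thus a morphism in $\CA$ which is bijective on cohomology. By lemma
\ref{mot}(2) it is an isomorphism, which proves (P2).

(3): Let $\CC$ be the set of strata. By lemma \ref{ss}(2), $t\Upsilon(h(X))$ lies
in $K^b(\Mot(\CC))$, so by lemma \ref{mot}(2) it is represented by a complex with
zero differentials and terms in $\Mot(\CC)$. An idempotent of such a complex acts
term by term. Hence, for a summand $M$ of $h(X)$, condition (P1) holds with
$P^a\in\Mot(\CC)$. If $M$ has pure cohomology then (\ref{na}) is an isomorphism by
lemma \ref{mot}(2), and (P2) follows.
\pfend

We can now prove theorem \ref{mt}, and with it the results of the introduction.
Let $X$, $K'$ and $z\in\CH^r(X)^0$ be as in its statement. We claim that, after
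enlarging $K'$ if necessary, $h(X_{K'})$ is a direct summand of an algebraically
pure motive over $K'$.

Suppose first that we are in case (1). Only finitely many varieties $X_i$ are
involved, and we may assume that they are geometrically connected. By theorem 6.5
of \cite{dj}, each of those of dimension at most two has, over some finite
extension of $K'$, an alteration $X_i'$ with a projective strictly semistable
model. The existence of such a model is preserved by further finite extensions of
the ground field (\cite{ha}; \cite{sa}, lemma 1.11), as is the existence of a
smooth model. So we may suppose that all the $X_i'$ and their models are defined
over $K'$ and its ring of integers. As $h(X_i)$ is a direct summand of $h(X_i')$,
the claim follows from parts (1) and (2) of proposition \ref{surf} and lemma
\ref{tens}. In case (2), $h(X_{K'})$ has pure cohomology and is a direct summand of
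the motive of the given alteration, so it is itself algebraically pure by
proposition \ref{surf}(3).

Twisting, we obtain a split injection $u$ of $h(X_{K'})\tw{r}$ into an
algebraically pure motive. Let $z'$ be the pull-back of $z$ to $K'$. The $l$-adic
classes of $u\circ z'$ vanish, so $o(u\circ z')=0$ by proposition \ref{van}. As $u$
is split, $o(z')=0$, and so $o(z)=0$ by lemma \ref{desc}. Theorem \ref{mt} now
follows from proposition \ref{obs}.

\end{document}
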